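\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbf{R}}

\title[Localization of nonnegative scalar curvature]{Area-minimizing hypersurfaces and the sharp threshold for localizing nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21, secondary 53C24, 83C05}

\begin{document}
\begin{abstract}
Let $\Omega=\{(y,z):z\ge0,\ |y|\le L(z)\}\subset\R^n$, where $n\ge3$ and $L$ is concave. We prove that a complete nonflat metric of nonnegative scalar curvature can be Euclidean outside $\Omega$ if and only if $\int^\infty z^2L(z)^{-n-1}dz<\infty$. The rigidity half (Theorem \ref{thm:main}) assumes no decay, and allows arbitrary topology and arbitrary ends. For $n\ge8$ it assumes an isoperimetric inequality, which holds for every uniformly Euclidean metric. In particular, the exponent $3/(n+1)$ in the gluing theorem of Mao and Tao is optimal for maximal initial data.
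\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Localization of nonnegative scalar curvature}

By the positive mass theorem (PMT) \cite{SY79,SY22,BW26}, a complete metric of nonnegative scalar curvature which is Euclidean outside a compact set is flat. Carlotto and Schoen \cite{CS16} showed that this fails when the compact set is replaced by a cone. Their metrics contain flat area-minimizing hyperplanes, and they are the reason why the effective versions of the PMT in \cite{CCE16,EK23,HSY24,HSY26} take the form they do. It is then natural to ask which regions of $\R^n$ can carry such a metric; see the survey \cite{Car21}. Mao and Tao \cite{MT22} went below cones. They constructed nontrivial vacuum initial data supported in $\{|y|\le z^\alpha\}\subset\R^{n-1}\times\R$ for $\frac3{n+1}<\alpha<1$. We know of no earlier matching obstruction.

In this paper we settle the question for convex regions of revolution. For a concave function $L:[0,\infty)\to[1,\infty)$ put
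\[
\Omega_L=\{(y,z)\in\R^{n-1}\times\R:\ z\ge0,\ |y|\le L(z)\}.
\]

\begin{theorem}\label{thm:main}
Let $n\ge3$ and suppose that
\begin{equation}\label{eq:div}
\int_1^\infty \frac{z^2}{L(z)^{n+1}}\,dz=\infty .
\end{equation}
Let $(M^n,g)$ be a complete connected manifold with $R_g\ge0$ which contains an open set isometric to $\R^n\setminus\Omega_L$. If $n\ge8$, assume also that for some $c>0$
\begin{equation}\label{eq:iso}
|\partial G|\ge c\,|G|^{\frac{n-1}n}\quad\text{for all bounded smooth domains }G\subset M .
\end{equation}
Then $(M,g)$ is isometric to $\R^n$.
\end{theorem}

\begin{theorem}\label{thm:ex}
Let $n\ge3$ and suppose that the integral in \eqref{eq:div} is finite. Then there is a smooth metric $g$ on $\R^n$ which equals the Euclidean metric outside $\Omega_L$, tends to it at infinity, and satisfies $R_g\ge0$, $R_g\not\equiv0$.
\end{theorem}

\begin{corollary}
Let $n\ge3$ and $0\le\alpha\le1$. A nonflat metric on $\R^n$ with $R_g\ge0$, uniformly equivalent to the Euclidean metric and equal to it outside $\{z\ge0,\ |y|\le(1+z)^\alpha\}$, exists if and only if $\alpha>\frac3{n+1}$.
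\end{corollary}

\begin{remark}\
\begin{itemize}
\item Maximal initial data with nonnegative energy density have $R_g\ge0$. So the range of exponents in \cite{MT22} cannot be enlarged for such data, not even to its endpoint. Non-maximal data are not treated here.
\item Under the usual pointwise fall-off conditions, a metric supported in $\{|y|\le(1+z)^{3/(n+1)}\}$ has zero mass for trivial reasons. But the examples of Theorem \ref{thm:ex} vary on the scale $L(z)$ rather than $z$. In Theorem \ref{thm:main} no mass need be defined.
\item For $n\le7$ the part of $M$ that replaces $\Omega_L$ is arbitrary. We do not know whether \eqref{eq:iso} can be dropped for $n\ge8$. It is used only to keep certain minimizers bounded.
\item The shape of the region matters. If $n\ge4$ and $0\le\varphi\in C_c^\infty(\R)$, the metric $dy^2+\big(1+\varphi(z)(1+|y|^2)^{\frac{3-n}2}\big)^2dz^2$ has $R\ge0$ and is Euclidean outside a slab.
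\end{itemize}
\end{remark}

\subsection{Outline of Proofs}

He, Shi and Yu \cite{HSY24,HSY26} study area-minimizing hypersurfaces in large cylinders, and show that positive mass drives them away. We measure the rate at which this happens. Let $D(a)$ be the amount by which the least area at height $a$ falls short of the area of a hyperplane. The proof is a discrete form of the inequality
\[
D'(a)\ \ge\ c\int_0^a \frac{D(z)^2}{L(z)^{n+1}}\,dz ,
\]
for which \eqref{eq:div} is the condition for blow-up.

The derivative $D'(a)$ is a Lagrange multiplier $\lambda$. Doubling the region below the minimizer gives a closed manifold which dominates a torus and whose negative scalar curvature has total size $O(\lambda)$. On it we solve the minimal surface equation $n$ times, and obtain coordinates whose Hessians have squared $L^2$ norm $O(\lambda)$. In these coordinates, an area deficit $D$ in a tube of radius $\rho$ and length $\sigma$ uses up at least $c\,\sigma D^2\rho^{-n-1}$ of this norm. Adding over dyadic heights gives the inequality.

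Several tools are borrowed. The compactification to a torus is due to Lohkamp \cite{Loh99}. Arbitrary ends are cut off by shielding, as in \cite{LUY24,LLU23}. The smoothing of singular mean convex boundaries is an idea of Gromov \cite{Gro14}. Coordinates of small distortion were built for the stability of the PMT by Dong and Song \cite{DS25} when $n=3$, and by Wang and Zhang \cite{WZ26} for all $n$. As far as we know, the use of minimal graphs and the conformal Laplacian for this purpose is due to \cite{WZ26}; the underlying computation goes back to \cite{SY81}. The examples in Theorem \ref{thm:ex} are an elementary relative of those in \cite{MT22}.

\subsection{Organization of The Paper}
Section 2 constructs the minimizers and the double. Section 3 constructs the coordinates. Theorem \ref{thm:main} is proved in Section 4, and Theorem \ref{thm:ex} in Section 5.

\section{Area-minimizing hypersurfaces with prescribed height}

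We write $P$ for perimeter and $c_n=\frac{4(n-1)}{n-2}$. Mean curvatures refer to the outward normal. Unless stated otherwise, $c$ and $C$ depend only on $n$ and $L$. We use the compactness and regularity theory of almost minimizers of perimeter \cite{Mag12,Sim83} without further comment. The one deep result on scalar curvature that we need is the following.

\begin{theorem}[\cite{SY79b,SY22}]\label{thm:geroch}
A closed oriented $n$-manifold with a map of degree one to $\mathbf T^n$ has no metric of positive scalar curvature.
\end{theorem}

In Sections 2--4 we assume \eqref{eq:div} and suppose that $(M,g)$ is a counterexample to Theorem \ref{thm:main}. We write $\Omega=\Omega_L$ and call $\R^n\setminus\Omega\subset M$ the Euclidean part. The function $L$ is nondecreasing and subadditive, and $L(z)/z$ is nonincreasing. By \eqref{eq:div}, $L(z)/z\to0$.

\subsection{An initial area deficit}

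\begin{lemma}\label{lem:red}
We may assume that $M$ is oriented and that the following holds for some $z_0\ge0$ and $D_0>0$. There is a smooth domain $F_0\subset M$ which agrees with $\{z<z_0\}$ in the Euclidean part and outside a compact set, and the area of $\partial F_0$ is smaller by $D_0$ than that of the hyperplane $\{z=z_0\}$.
\end{lemma}

\begin{proof}
A complete flat manifold containing a half-space has Euclidean volume growth, so it is $\R^n$. Hence $g$ is not flat. Since $\R^n\setminus\Omega$ is simply connected, the hypotheses pass to the orientation cover.

Take a bounded connected smooth domain $G$ containing a nonflat point and a closed ball $B\subset\{z<-2\}$. Suppose that the adjoint of the linearized scalar curvature operator has a kernel on $G$. Then $g$ is static vacuum on $G$. It is therefore analytic, up to the zero set of the potential from either side \cite{Cor00,Chr05}. As it is flat on $B$, it is flat on $G$, which is false.

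So Corvino's theorem \cite[Theorem 1]{Cor00} applies. Given $0\le f\in C_c^\infty(B)$, $f\not\equiv0$, and small $\epsilon>0$, there is a smooth metric $g+k$ with scalar curvature $R_g+\epsilon f$, where $k$ is supported in $\overline G$. Its proof gives $\|k\|_{C^2}=O(\epsilon)$. In $\{z\le-1\}$ we have $\partial_i\partial_jk_{ij}-\Delta\tr k=\epsilon f+O(\epsilon^2)$. Integration in $y$ gives
\[
-\frac{d^2}{dz^2}\int\sum_{i<n}k_{ii}\,dy=\epsilon\int f\,dy+O(\epsilon^2).
\]
Hence $\{z=-1\}$ has less area in $g+k$ than in $g$ when $\epsilon$ is small. Finally, $g+k$ is Euclidean outside a translate of $\Omega_{L+C}$ for some $C$. The function $L+C$ satisfies \eqref{eq:div}, and \eqref{eq:iso} is preserved.
\end{proof}

\subsection{The variational problem}

Let $s$ be large. Put $T_s=\R^{n-1}/(s\mathbf Z)^{n-1}$, with fundamental domain $|y|_\infty\le s/2$. Remove from $M$ the Euclidean sets $\{z<-s\}$ and $\{|y|_\infty>s/2,\ z\le5s\}$. Glue the opposite faces of $\{|y|_\infty=s/2,\ -s\le z<5s\}$, and delete their upper rim. The resulting manifold $M_s$ has boundary $T_s\times\{-s\}$, which we call the bottom and do not count in perimeters. It contains the flat piece
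\[
P_s=(T_s\times[-s,5s))\setminus\Omega .
\]
It is incomplete only inside the obstacle $\mathcal O=\{|y|>s/4,\ 4s<z<6s\}$.

We use a second large parameter $N$ and a function $h$, chosen as follows.
\begin{itemize}
\item If $n\le7$, let $\mathsf d\ge0$ be a smooth proper function on $M$ with $|\nabla \mathsf d|\le1$ which vanishes at the Euclidean points with $|y|_\infty,|z|\le6s$. For regular values $N$ of $\mathsf d$ put $h=3/(N-\mathsf d)$ on $\{\mathsf d<N\}$. Then $|\nabla h|\le h^2/3$.
\item If $n\ge8$, put $h=-\eta/N$. Here $\eta>0$ is smooth, bounded, integrable, and equal to $1$ at the same points.
\end{itemize}
We always take $N$ large depending on $s$. The symbol $\omega_N$ denotes positive quantities that tend to $0$ as $N\to\infty$ with $s$ fixed, uniformly in the height $a$ below.

Fix a smooth function $\chi_0\ge0$ on $T_1$ with integral $1$, supported in $\{|y|\ge1/8\}$, and put $\chi(y)=s^{1-n}\chi_0(y/s)$ on $P_s$ and $\chi=0$ elsewhere. A set $F\subset M_s$ of finite volume and perimeter is \emph{admissible} if it contains $T_s\times[-s,-s/2]$, avoids $\mathcal O$, and lies in $\{\mathsf d<N\}$ when $n\le7$. For $a\in[0,3s]$ define
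\[
v(F)=-s+\int_F\chi,\qquad J_a(F)=P(F)+\int_Fh+\frac{s^{n-3}}2\,(v(F)-a)^2,\qquad I(a)=\inf_FJ_a(F).
\]
Thus $v(F)$ is a mean height of $\partial F$.

A minimizer exists and is bounded. For $n\le7$ it stays away from $\{\mathsf d=N\}$, because $h$ blows up there. For $n\ge8$, \eqref{eq:iso} bounds the volumes along a minimizing sequence. The volume $V(r)$ of a minimizer outside a large ball of radius $r$ then satisfies $cV^{(n-1)/n}\le-2V'+V\sup|h|$, so it vanishes for large $r$.

For a minimizer $F$ we write $\Sigma$ for its boundary without the bottom, and
\[
\lambda=s^{n-3}(v(F)-a).
\]
The function $I$ is semiconcave, and $I'(a)=-\lambda$ wherever it is differentiable.

\begin{lemma}\label{lem:flat}
There is a convex set $\Omega^*=\{z\ge-C_*,\ |y|\le C_*L(z+C_*)\}$, with $C_*=C_*(n,L)\geq 1$, such that the following holds. Given a small $\delta>0$, if $s$ is large then every minimizer has these properties.
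\begin{enumerate}
\item $|\lambda|\le\delta s^{n-2}$. In $P_s\cap\{|y|\ge\delta s\}$, $F$ is the region below the graph of a function $\phi$ with $s^{-1}|\phi-a|+|\nabla\phi|\le\delta$. The Euclidean points of $F$ with $z\ge4s$ lie within $\delta s$ of $\Omega$.
\item $\Sigma$ is smooth outside a closed set of dimension at most $n-8$, and $H=-h-\lambda\chi$.
\item $F$ contains $(P_s\setminus\Omega^*)\cap\{z\le a-s/4\}$ and avoids $(P_s\setminus\Omega^*)\cap\{a+s/4\le z\le4s\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compare $F$ with $P_s\cap\{z<a\}$ minus the tube $\{|y|\le2L(5s),\ z\ge-1\}$. This gives $P(F)\le(1+o(1))s^{n-1}$ and $|v(F)-a|=o(s)$ as $s\to\infty$.

Rescale by $1/s$. Then $\Omega$ shrinks to a half-line, which is removable for sets of finite perimeter. A subsequential limit of $F$ has perimeter at most $1$. It avoids the obstacle, so it has finite volume in $\{z>5\}$ by the relative isoperimetric inequality. Hence almost every vertical line starting at the bottom leaves it. The limit is therefore the slab below the limit height. In particular $F$ has perimeter $o(s^{n-1})$ away from $P_s\cap\{|z-a|<\delta s\}$.

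In Euclidean balls of radius comparable to $\delta s$, $F$ is an almost minimizer with constant $C/s$. Near $\mathcal O$ this holds for inward variations, and near the bottom for outward ones. The one-sided density estimates show that $\Sigma$ avoids all such balls away from the limit plane and from $\Omega$. So $\Sigma$ touches neither obstacle. The regularity theorem and the first variation now give (1) and (2).

For (3), take a height $z_1\le4s$ with $|z_1-a|\ge s/4$, and put $\Phi=|y|^2-\frac12(z-z_1)^2$. The trace of $\nabla^2\Phi$ on any hyperplane is at least $1$. On $\Sigma_1=\Sigma\cap P_s\cap\{|z-z_1|\le s/8\}$ we have $|y|\le\delta s$, so $|H||\nabla\Phi|<1$, and $\Phi<0$ at the two extreme heights. Apply the first variation formula to $(\Phi-t)_+\nabla\Phi$. It shows that $\Phi\le t$ on $\Sigma_1$ whenever $t$ exceeds the values of $\Phi$ on $\Omega$ and at the extreme heights. Subadditivity and $L(z)=o(z)$ give
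\[
\sup_\Omega\Phi\le2L(z_1^+)^2+C-\tfrac14(z_1^-)^2 .
\]
Hence $\Sigma_1\cap\{z=z_1\}\subset\Omega^*$ for a suitable $C_*$. Together with (1), this proves (3).
\end{proof}

\subsection{Doubling the region below a minimizer}

Fix $0\le\beta_0\in C_c^\infty((-1,-\frac12))$ with integral $1$. Put $\beta=s^{-n}\beta_0(z/s)$ on $P_s$, $\beta=0$ elsewhere, and $\langle\psi\rangle^2=\int\beta\psi^2$.

\begin{lemma}\label{lem:form}
There is a compact connected smooth domain $F'\subset F$, bounded by the bottom and a hypersurface $\Sigma'$, with the properties of $F$ in Lemma \ref{lem:flat}(1),(3), such that for all $\psi$
\[
\mathcal Q(\psi):=\int_{F'}\big(c_n|\nabla\psi|^2+R_g\psi^2\big)+2\int_{\Sigma'}H\psi^2\ \ge\ \frac12\int_{F'}|\nabla\psi|^2-(C\lambda_+-c\lambda_-+\omega_N)\langle\psi\rangle^2 .
\]
\end{lemma}

\begin{proof}
The set $P'=F'\cap P_s\cap(\{|y|\ge s/16\}\cup\{z\le-s/4\})$ will be a uniformly Lipschitz domain at scale $s$. By the Poincar\'e and trace inequalities on it, each of $\langle\psi\rangle^2$ and $\int_{\Sigma'}\chi\psi^2$ is at most $C$ times the other, up to $Cs^{2-n}\int|\nabla\psi|^2$. Since $c_n>4$ and $\lambda=o(s^{n-2})$, it suffices to arrange that $H\ge-h_+-\lambda\chi$ and
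\begin{equation}\label{eq:trace}
\int_{\Sigma'}h_+\psi^2\le\frac32\int_{F'}|\nabla\psi|^2+\omega_N\Big(\int_{P'}\psi^2+\int_{\Sigma'\cap P'}\psi^2\Big).
\end{equation}

\textbf{Case 1: $n\le7$.} Let $F'$ be the component of $F$ containing the bottom. Let $\theta$ be a cutoff equal to $1$ outside $P'$ and to $0$ on $P'\cap(\{|y|\ge s/8\}\cup\{z\le-s/2\})$. Put $f=\theta^2h\psi^2$ on $F'$. Compare $F$ with $F\setminus\{f>t\}$ and integrate in $t$. This gives $\int_{\Sigma'}f\le\int_{F'}(|\nabla f|-hf)$. The right side is at most
\[
\int_{F'}\theta^2\Big(2h|\psi||\nabla\psi|-\tfrac23h^2\psi^2\Big)+\omega_N\int_{P'}\psi^2 ,
\]
and \eqref{eq:trace} follows.

\textbf{Case 2: $n\ge8$.} Here $h_+=0$, and $H=\eta/N>0$ off the support of $\chi$. Let $t=\dist(\cdot,\Sigma)$ on $F$, and let $r$ be very small. If $r/2<t(x)<2r$, a nearest point $p\in\Sigma$ is regular, because its tangent cones lie in a half-space. Bend $\Sigma$ slightly outward near $p$. The distance to the bent piece is a smooth upper barrier for $t$ at $x$. By the Riccati equation, its level set has principal curvatures at least $-C/r$ and mean curvature at least $H(p)-o(1)$ as $r\to0$.

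Take $K$ large. On $\{r/2<t<2r\}\setminus(P_s\cap\{|y|\ge s/9\})$, the semiconvex function $e^{-Kt/r}$ then has a Hessian whose trace on every hyperplane is bounded below by a positive constant, in the barrier sense. Riemannian convolution preserves this property \cite{GW79,Wu87}, and it converges in $C^2$ where $t$ is smooth. So we may smooth the function and patch it to the original one in $P_s\cap\{s/12<|y|<s/10\}$.

A regular level near $t=r$ bounds a smooth domain; let $F'$ be its component containing the bottom. Its boundary has $H>0$ in the set above. Elsewhere it is parallel to $\Sigma$, so $H\ge\eta/N-\lambda\chi-o(1)\ge-\lambda\chi$. Lemma \ref{lem:flat}(1),(3) persist after we enlarge $\delta$ and $C_*$ slightly.
\end{proof}

Let $Z$ be the double of $F'$. It has a map of degree one to $\mathbf T^n$. The first $n-1$ components are given by $y$, cut off to $0$ near the axis and extended by $0$ outside $P_s$. The last component winds once around the circle across the doubled layer $\{z\le-s/2\}$.

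\begin{proposition}\label{prop:double}
We have $\lambda\ge-\omega_N$. Moreover, with $\Lambda=C\lambda_++\omega_N=o(s^{n-2})$, there are a reflection invariant metric $\bar g$ on $Z$ and a function $\psi_0>0$ on $F'$ such that
\[
R_{\bar g}\ge-\Lambda\beta\psi_0^{-\frac4{n-2}},\qquad\langle\psi_0\rangle=1,\qquad\int_{F'}|\nabla\psi_0|^2\le\Lambda ,
\]
and $|\Delta\psi_0|\le C\Lambda s^{-n}\psi_0$ in the Euclidean part. The metric $g'=\psi_0^{-4/(n-2)}\bar g$ equals $g$ outside an arbitrarily thin collar of $\Sigma'$, and it is as $C^0$-close to $g$ as we wish.
\end{proposition}

\begin{proof}
By the Poincar\'e and trace inequalities on $F'$, there is $0<\epsilon<\omega_Ns^{-n}$ with
\[
\epsilon\Big(\int_{F'}\psi^2+\int_{\Sigma'}\psi^2\Big)\le\frac14\int_{F'}|\nabla\psi|^2+\omega_N\langle\psi\rangle^2 .
\]
Minimize $\mathcal Q$ minus the left side, subject to $\langle\psi\rangle=1$. Let $\psi_0>0$ be a minimizer and $\kappa$ the minimum. The metric $\psi_0^{4/(n-2)}g$ has scalar curvature $(\kappa\beta+\epsilon)\psi_0^{-4/(n-2)}$. It makes $\Sigma'$ strictly mean convex, and it reflects smoothly across the bottom.

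By \cite[Theorem 5]{BMN11} we may change it in a thin collar of $\Sigma'$, by a $C^0$-small amount and keeping $R>0$ there, so that it has the form $dt^2+(1-Kt^2)g_{\Sigma'}$ near $\Sigma'$. The double $\bar g$ is then smooth. Theorem \ref{thm:geroch} forces $\kappa<0$. Lemma \ref{lem:form} now gives
\[
\frac14\int|\nabla\psi_0|^2+c\lambda_--C\lambda_+-\omega_N\le\kappa<0,
\]
and all the assertions follow.
\end{proof}

Define the \emph{area deficit at scale $s$} by
\[
D(s)=\liminf_{N\to\infty}\Big(s^{n-1}-\max_{2s\le a\le3s}I(a)\Big),
\]
and put $\rho(s)=C_*L(9s)$. For large $s$ we have $\Omega^*\cap\{z\le8s\}\subset\{|y|\le\rho(s)\}$, and
\begin{equation}\label{eq:D}
D_0\le D(s)\le C\rho(s)^{n-1}.
\end{equation}
Indeed, $I(z_0)\le s^{n-1}-D_0+\omega_N$ by Lemma \ref{lem:red}, and $I'\le\omega_N$ by Proposition \ref{prop:double}. The upper bound holds because every vertical line with $|y|>\rho(s)$ crosses $\Sigma$, by Lemma \ref{lem:flat}(3).

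\section{Coordinates from minimal graphs}

In this section $a\in[s,2s]$, and $F'$, $Z$, $\bar g$, $\Lambda$ are as above. Let $\Gamma=\{y=0,\ z\ge0\}$. We have $\Lambda=o(s^{n-2})$, and $sH=o(1)$ on the graphical part of $\Sigma'$. So elliptic estimates give, for each $\delta>0$,
\begin{equation}\label{eq:psi0}
\psi_0\to1\ \text{ uniformly on }F'\cap P_s\cap\{\dist(\cdot,\Gamma)\ge\delta s\}\quad\text{as }s\to\infty .
\end{equation}
In particular $R_{\bar g}\ge-C\Lambda\beta$.

\subsection{The Hessian estimate}

We define functions $\zeta_1,\dots,\zeta_n$ on $F'$, depending on a small $\delta$. For $k<n$, let $\zeta_k\in\R/s\mathbf Z$ equal $y_k$ where $|y|\ge2\delta s$, and $0$ where $|y|\le\delta s$ and outside $P_s$. Let $\zeta_n$ equal $z$ outside the $3\delta s$-neighbourhood of $\Gamma\cup\{z=a\}$. Let it equal $a$ near $\Sigma'$, within $\delta s$ of $\Gamma$, and outside $P_s$. We can arrange that the integral of $|\nabla\zeta_k|$ over the transition regions is at most $C\delta s^n$.

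Extend $d\zeta_k$ to a closed form $\alpha_k$ on $Z$, by even reflection for $k<n$ and by odd reflection for $k=n$. The class of $\alpha_k$ does not depend on $\delta$.

There is a unique closed form $du_k$ in this class with
\[
\Div_{\bar g}(\nabla u_k/W_k)=0,\qquad W_k=(1+|du_k|_{\bar g}^2)^{1/2}.
\]
To see this, apply the continuity method to $\tau\alpha_k$, $0\le\tau\le1$. A solution minimizes $\int_ZW_k$ in its class, so its graph has bounded area. The monotonicity formula then bounds its oscillation on small balls, and the interior gradient estimate \cite{Spr07} applies.

By uniqueness $du_k$ has the symmetry of $\alpha_k$. So we obtain a map
\[
U=(u_1,\dots,u_n):F'\to T_s\times\R ,
\]
where $u_n$ is constant on the bottom and on $\Sigma'$, with values differing by $a+s$. Let $\hat g_k=\bar g+du_k^2$ be the metric of the $k$-th graph and $A_k$ its second fundamental form.

\begin{lemma}\label{lem:hess}
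For $1\le k\le n$ there is a function $\psi_k>0$ on $F'$ with $\langle\psi_k\rangle=1$ and
\begin{equation}\label{eq:hess}
\int_{F'}\big(|\nabla\psi_k|^2_{\hat g_k}+\psi_k^2|A_k|^2\big)\,dv_{\hat g_k}\le C\Lambda\int_{F'}\beta\psi_k^2\,dv_{\hat g_k}.
\end{equation}
It solves $-c_n\Delta_{\hat g_k}\psi_k+R_{\hat g_k}\psi_k=\kappa_k\psi_k$, where $|\kappa_k|\le C\Lambda s^{-n}$.
\end{lemma}

\begin{proof}
Let $\psi_k$ be the first eigenfunction of the conformal Laplacian of $(Z,\hat g_k)$. It is even, and $\kappa_k\le0$ by Theorem \ref{thm:geroch}. The graph is stable, since $1/W_k$ is a positive Jacobi field. The Gauss equation in $Z\times\R$ reads $R_{\hat g_k}=R_{\bar g}+|A_k|^2-2(|A_k|^2+\mathrm{Ric}(\nu,\nu))$. Hence, with all integrals taken in $\hat g_k$,
\[
0\ge\kappa_k\int_Z\psi_k^2\ge\int_Z(c_n-2)|\nabla\psi_k|^2+(R_{\bar g}+|A_k|^2)\psi_k^2 .
\]
Now use $R_{\bar g}\ge-C\Lambda\beta$.
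\end{proof}

\subsection{Pointwise estimates in the Euclidean part}

Put $V_\delta=P_s\cap\{\dist(\cdot,\Gamma)\ge\delta s,\ z\le a-\delta s\}$.

\begin{lemma}\label{lem:start}
Fix $\delta>0$. As $s\to\infty$, after rescaling by $1/s$, we have $du_k\to dx_k$ and $\psi_k\to1$ in $C^2(V_\delta)$. Moreover $\int_{F'\setminus V_\delta}(W_1-1)\,dv_{\bar g}\le C\delta s^n$ for large $s$. In particular the right side of \eqref{eq:hess} is at most $C\Lambda$.
\end{lemma}

\begin{proof}
Comparison with $\zeta_k$ for arbitrarily small $\delta$, and \eqref{eq:psi0}, give
\[
\int_{F'}(W_k-1)\,dv_{\bar g}\le(\sqrt2-1)s^{n-1}(a+s)+o(s^n).
\]
For $k<n$, let $S_k$ be the union of the closed lines in the direction $y_k$ that lie in $V_\delta$. Let $S_n$ be the union of the vertical segments from the bottom to $\Sigma'$ with $|y|\ge\delta s$. The Euclidean volume of $S_k$ and the integral of $\partial_ku_k$ over $S_k$ both equal $s^{n-1}(a+s)+O(\delta s^n)$. Therefore
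\[
\int_{S_k}\Big(\sqrt{1+|du_k|^2}-\frac{1+\partial_ku_k}{\sqrt2}\Big)dx+\int_{F'\setminus S_k}(W_k-1)\,dv_{\bar g}\le C\delta s^n .
\]
Both integrands are nonnegative, and the first is at least $c\min\{|du_k-dx_k|,|du_k-dx_k|^2\}$. This gives the integral bound. As $\delta$ is arbitrary, it also gives $du_k\to dx_k$ in $L^1_{loc}$ after rescaling. The graphs are area-minimizing, so they converge smoothly by Allard's theorem; at the bottom we work in $Z$. The claim on $\psi_k$ follows from Lemma \ref{lem:hess}, the Poincar\'e inequality and elliptic estimates.
\end{proof}

\begin{lemma}\label{lem:down}
Given $\epsilon_0>0$, there is $K=K(n,L,\epsilon_0)$ with the following property for large $s$. At every point of $P_s\cap\{z\le s/2\}$ whose distance from $\Omega^*$ is at least $r_0:=K\Lambda^{1/(n-2)}$,
\[
|dU-\mathrm{Id}|+\sum_{k=0}^n|\psi_k-1|\le\epsilon_0 .
\]
\end{lemma}

\begin{proof}
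Call the left side the deviation. Let $r(x)=\dist(x,\Omega^*)$ and $\epsilon(r)=(\Lambda r^{2-n})^{1/2}$. Where $r\ge s/40$ the deviation is $o(1)$, by Lemma \ref{lem:start}. Any other point lies on a normal ray of the convex set $\Omega^*$, and $z$ does not increase outward along this ray. We move inward along it through points $x_j$, with $r_j=r(x_j)$ decreasing from $s/20$ by ratios in $[\frac9{10},1)$. The balls $B(x_j,r_j/2)$ lie in $F'$ by Lemma \ref{lem:flat}(3).

Suppose that the deviation is at most a small constant $\epsilon_1$ on $B(x_j,r_j/100)$, and that $r_j\ge r_0$. By Proposition \ref{prop:double} and elliptic estimates, the scaled derivatives of $\psi_0$ on $B(x_j,r_j/3)$ are $O(\epsilon(r_j))$.

We claim that $du_k$ is close to $dx_k$ in the scaled $C^2$ norm on $B(x_j,r_j/4)$, if $\epsilon_1$ and $1/K$ are small. Otherwise a sequence of rescaled subgraphs converges to a perimeter minimizer in a Euclidean cylinder whose boundary contains an open piece of the graph of $x_k$. The singular set has codimension at least $7$ in this boundary. So by unique continuation the boundary contains the whole graph. Being a generalized subgraph, the limit is then the subgraph of $x_k$, and Allard's theorem gives a contradiction.

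Harnack's inequality now bounds $\psi_k$ above and below on a slightly smaller ball. By \eqref{eq:hess} and Schauder estimates, first for $u_k$ and then for $\psi_k$,
\[
|\partial^2U|+\sum_k|\partial\psi_k|\le C\epsilon(r_j)/r_j\quad\text{on }B(x_j,r_j/5).
\]
This ball contains $B(x_{j+1},r_{j+1}/100)$. So the deviation there exceeds that at $x_j$ by at most $C\epsilon(r_j)$. We may take all ratios but the last equal to $\frac9{10}$. Then $\sum_j\epsilon(r_j)\le CK^{(2-n)/2}$, and the induction closes when $K$ is large.
\end{proof}

We fix a small $\epsilon_0=\epsilon_0(n)$ and normalize $u_n$ to vanish at $(0,-C_*-r_0)$.

\subsection{Charts on dyadic blocks}

On $F'$ define
\[
\gamma=\Big(1-2\sum_{k,l}|\bar g(du_k,du_l)-\delta_{kl}|-2\sum_{k=0}^n|\psi_k-1|\Big)_+,\qquad
d\mathfrak m=\mathbf 1_{\{\gamma>0\}}\Big(|\nabla^2U|^2+\sum_{k=0}^n|\nabla\psi_k|^2\Big)dv_{\bar g}.
\]
On $\{\gamma>0\}$ the metrics $g,\bar g,\hat g_k$ and the pull-back of the flat metric by $U$ are uniformly equivalent. Hence $\mathfrak m(F')\le C\Lambda$ and $|\nabla\gamma|^2dv_{\bar g}\le C\,d\mathfrak m$. Put $\mathfrak m(\sigma)=\mathfrak m(\{\sigma/2\le u_n\le5\sigma\})$. These sets have bounded overlap for dyadic $\sigma$, so
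\begin{equation}\label{eq:sum}
\sum_i\mathfrak m(2^i)\le C\Lambda .
\end{equation}

The slab $\mathcal T=T_s\times(-s/2,s/2)$ is disjoint from $U(\partial F')$. For $x\in\mathcal T$, let $\gamma_1(x)\ge\gamma_2(x)$ be the two largest values of $\gamma$ on $U^{-1}(x)$, counted with multiplicity and completed by zeros. Locally they are the two largest among finitely many functions $\gamma\circ(\text{local inverse of }U)$. So they are Lipschitz, and for $X\subset\mathcal T$
\begin{equation}\label{eq:sheets}
\int_X|\nabla\gamma_1|^2+|\nabla\gamma_2|^2\le C\,\mathfrak m(U^{-1}(X)).
\end{equation}
For fixed $\delta$ and large $s$, $U$ is injective on $V_\delta$. Also $W_1-1\ge c$ on $\{\gamma>0\}$. So Lemma \ref{lem:start} shows that $\{\gamma_2>0\}$ has volume at most $C\delta s^n$, which is less than half that of $\mathcal T$ if $\delta$ is small. The Sobolev inequality on $\mathcal T$ gives
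\begin{equation}\label{eq:second}
|\{\gamma_2>1/4\}|\le C\Lambda^{\frac n{n-2}} .
\end{equation}

\begin{proposition}\label{prop:chart}
There is $c_0>0$ with the following property. Let $\sigma$ be large, $s\ge16\sigma$, $\rho=\rho(\sigma)$, and suppose that $\Lambda\le c_0\rho^{n-2}$. On $\mathcal C=\{|y|<5\rho,\ \sigma<z<4\sigma\}$ there are a Lipschitz function $0\le e\le\frac12$ and an embedding $\Theta:\{e<\frac12\}\to F'$ such that:
\begin{enumerate}
\item $e=0$ for $|y|\ge4\rho$, and $\int|\nabla e|^2\le C\,\mathfrak m(\sigma)$.
\item $\Theta$ is the inclusion for $|y|\ge3\rho$. The image of the rest contains no Euclidean point with $z\le-\sigma/2$, and none with $|y|\ge3\rho$, $z<7\sigma$.
\item The $g'$-area of the image of a hypersurface $S$ is at least $\int_S(1-e)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $c_0$ we have $r_0\le\rho$, so Lemma \ref{lem:down} applies on $\{|y|\ge2\rho,\ z\le7\sigma\}$. Cover the $z$-axis by overlapping intervals of length about $\rho$, with a subordinate partition of unity $\pi_j(z)$. Over the $j$-th interval, let $\ell_j$ be the best affine $L^2$ approximation of $U$ on the collar $2\rho<|y|<4\rho$. The collar is connected because $n\ge3$. Put
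\[
\tilde U=\theta_0U+(1-\theta_0)\sum_j\pi_j\ell_j\quad\text{on }T_s\times[-s,7\sigma),
\]
where $\theta_0(y)$ rises from $0$ at $|y|=2\rho$ to $1$ at $|y|=3\rho$.

The Poincar\'e inequality on the collar pieces gives $|d\tilde U-\mathrm{Id}|\le C\epsilon_0$ and $\int_{\mathcal C}|\partial^2\tilde U|^2\le C\mathfrak m(\sigma)$. So $\tilde U$ is injective. By the normalization of $u_n$, it maps $\mathcal C$ into $T_s\times(\sigma/2,5\sigma)\subset\mathcal T$.

Write $\tilde\gamma_i=\gamma_i\circ\tilde U$. Where $|y|\ge3\rho$, let $\Theta$ be the inclusion. Where $|y|<3.5\rho$, $\tilde\gamma_1>\frac58$ and $\tilde\gamma_2<\frac38$, let $\Theta(x)$ be the point of $U^{-1}(\tilde U(x))$ at which $\gamma$ is largest. The two definitions agree on the overlap, since $\gamma\ge\frac34$ in the Euclidean collar. The map $\Theta$ is smooth and $U\circ\Theta=\tilde U$, so $\Theta$ is an embedding. This identity also gives (2): $U=\tilde U$ on $\{|y|\ge3\rho,\ z<7\sigma\}$, and $u_n<0$ at the Euclidean points with $|y|<3\rho$, $z\le-\sigma/2$.

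Let $e_1=|\Theta^*g'-g_{\R^n}|$, which vanishes for $|y|\ge3\rho$. The inverse of the matrix $\Theta^*g'$ is $d\tilde U^{-1}\,(g'(du_k,du_l))\,d\tilde U^{-T}$. Hence $\int|\nabla e_1|^2\le C\mathfrak m(\sigma)$. Let $\theta_1(y)$ fall from $1$ at $|y|=3.5\rho$ to $0$ at $|y|=4\rho$, and put
\[
e=\min\Big\{\tfrac12,\ C_ne_1+4\big(\tfrac34-\tilde\gamma_1\big)_++4\theta_1\big(\tilde\gamma_2-\tfrac14\big)_+\Big\},
\]
with $e=\frac12$ where $\Theta$ is not defined. This function is Lipschitz, and (3) holds if $C_n$ is large.

In view of \eqref{eq:sheets}, only the term $\int|\nabla\theta_1|^2(\tilde\gamma_2-\frac14)_+^2$ remains to be bounded. Cut $\mathcal C$ into pieces of height about $\rho$. By \eqref{eq:second}, $(\tilde\gamma_2-\frac14)_+$ vanishes on half of each piece if $c_0$ is small. So the Poincar\'e inequality bounds this term by $C\int_{\mathcal C}|\nabla\tilde\gamma_2|^2$.
\end{proof}

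\section{Proof of Theorem \ref{thm:main}}

Put
\[
\mu(\sigma)=D(\sigma)/\sigma,\qquad q(\sigma)=\sigma^3/\rho(\sigma)^{n+1}.
\]
From now on we choose $g'$ in Proposition \ref{prop:double} so close to $g$ that areas up to $2s^{n-1}$ change by less than $D_0/10$.

\subsection{The cost of an area deficit}

\begin{proposition}\label{prop:cost}
For each $\epsilon>0$ there are $c_\epsilon,\sigma_\epsilon>0$ such that, in the setting of Proposition \ref{prop:chart} and for $\sigma\ge\sigma_\epsilon$,
\[
\mathfrak m(\sigma)\ge\min\{c_\epsilon\,q(\sigma)\mu(\sigma)^2,\ \mu(\sigma)/\epsilon\}.
\]
\end{proposition}

\begin{proof}
Write $D=D(\sigma)$ and $A=\sigma^{n-1}$. Extend $e$ by zero to $\mathcal B=T_\sigma\times(\sigma,4\sigma)$ and put $E=\int|\nabla e|^2$. Then $E\le C\mathfrak m(\sigma)\le C\rho^{n-2}$. By the weak type estimate for the maximal function, there is $a\in[2\sigma,3\sigma]$ with
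\begin{equation}\label{eq:max}
\int_{|z-a|<\ell}|\nabla e|^2\le C\ell E/\sigma\quad\text{for all }\ell>0 .
\end{equation}
Let $F$ be a minimizer of $J_a$ at the scale $\sigma$, with its own parameter $N$ very large, and let $v=v(F)$.

\textbf{Step 1: Transplanting $F$ to Euclidean space.}
By the coarea formula and the Poincar\'e inequality in $y$, there is $t\in(\frac14,\frac12)$ with
\[
P(\{e>t\})\le16\int e|\nabla e|\le C\rho E .
\]
Let $G\subset\mathcal B$ equal $\Theta^{-1}(F)\cap\{e<t\}$ in $\mathcal C$, and $F$ outside $\mathcal C$. This makes sense, and no part of $\partial F$ is counted twice. Indeed, by Proposition \ref{prop:chart}(2) and Lemma \ref{lem:flat}(1), $F$ meets the image of $\Theta$ only in the part common to $M_s$ and $M_\sigma$. Proposition \ref{prop:chart}(3) and $D\ge D_0$ give
\begin{equation}\label{eq:G}
\int_{\partial^*G}(1-e)+\frac{\sigma^{n-3}}2(v-a)^2\le A-\frac D2+C\rho E .
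\end{equation}
Every vertical line with $|y|>4\rho$ crosses $\partial G$. So $P(G;\{|y|\le4\rho\})\le C\rho^{n-1}$.

We may assume that $G$ is empty near $z=4\sigma$. To see this, note that $G\cap\{z>3.5\sigma\}$ lies in $\{|y|\le4\rho\}$. For $3.5\sigma<b<4\sigma$ let $m(b)=|G\cap\{z=b\}|$ and $p(b)=P(G;\{z>b\})$. If $m>p/2$ almost everywhere, the isoperimetric inequality in the slices gives $-p'\ge cp^{(n-2)/(n-1)}>0$. Then $p(3.5\sigma)\ge c\sigma^{n-1}$, which is false for large $\sigma$. So we can cut $G$ at a height where $m\le p/2$, and this preserves \eqref{eq:G}. In the same way we may assume that $G$ is full near $z=\sigma$.

Let $\nu=(\nu',\nu_n)$ be the outward normal of $G$, so that $\int_{\partial^*G}\nu_n=A$. Put
\[
X=\int_{\partial^*G}(1-\nu_n)+\sigma^{n-3}(v-a)^2,\qquad Y=\int_{\partial^*G}e\,\nu_n .
\]
Since $e\le\frac12$, \eqref{eq:G} implies
\begin{equation}\label{eq:XY}
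\tfrac12D+\tfrac12X\le Y+C\rho E .
\end{equation}
Also $X\le C\rho^{n-1}$, by \eqref{eq:G} and the bound on the perimeter in the tube.

\textbf{Step 2: The height of $G$ near the tube.}
Since $|\nu'|^2\le2(1-\nu_n)$, for $r\ge\rho$ we have
\begin{equation}\label{eq:tilt}
\int_{\partial^*G\cap\{|y|<r\}}|\nu'|\le C(Xr^{n-1})^{1/2}.
\end{equation}
The vertical lines that meet $\partial^*G$ more than once have measure at most $X/2$. So they fill less than half of a ball $B=\{|y|<C\rho\}$ containing $\{|y|\le4\rho\}$. Apply the $L^1$ Poincar\'e inequality on each slice $B\times\{z\}$, and average over the remaining lines. We find a line with a single crossing, at a height $b$, such that
\begin{equation}\label{eq:sym}
|(G\,\triangle\,\{z<b\})\cap\{y\in B\}|\le C\rho^{\frac{n+1}2}X^{1/2}.
\end{equation}

Let $k(y)=\sigma+\int\mathbf 1_G(y,z)\,dz$. Then $\int\chi k=v$, and the variation of $k$ on $\{|y|<r\}$ is bounded by \eqref{eq:tilt}. So the means of $k$ over balls of radii $r$ and $2r$ differ by at most $Cr^{(3-n)/2}X^{1/2}$. The same bound with $r=\sigma$ compares the last of these means with $v$, and $v$ with $a$. Summing over dyadic $r$ and using \eqref{eq:sym}, we get
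\begin{equation}\label{eq:height}
|b-a|\le C\rho^{\frac{3-n}2}X^{1/2}\log(\sigma/\rho).
\end{equation}

\textbf{Step 3: Estimate of $Y$.}
By the divergence theorem,
\[
Y=\int_{z=b}e+\int(\mathbf 1_G-\mathbf 1_{\{z<b\}})\,\partial_ze .
\]
Put $\ell=\rho+|b-a|$. Averaging over $|z-a|<\rho$, the Poincar\'e inequality in $y$, and \eqref{eq:max} give
\[
\int_{z=b}e\le C\int_{|z-a|<\ell}|\nabla e|\le C\ell\,(\rho^{n-1}E/\sigma)^{1/2}.
\]
By \eqref{eq:sym}, the other term is at most $C\rho^{(n+1)/4}X^{1/4}E^{1/2}$. Insert \eqref{eq:height}, and absorb $X$ in \eqref{eq:XY} by Young's inequality. This yields
\[
D\le C\Big(\frac{\rho^{n+1}E}\sigma\Big)^{1/2}+C\rho^{\frac{n+1}3}E^{2/3}+C\Big(\frac\rho\sigma+\frac{\rho^2}{\sigma^2}\log^2\frac\sigma\rho\Big)\sigma E .
\]
The middle term equals $C(\rho^{n+1}E/\sigma)^{1/3}(\sigma E)^{1/3}$, and $\rho/\sigma\to0$. So for every $\epsilon'>0$ and large $\sigma$,
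\[
\mu\le C_{\epsilon'}(E/q)^{1/2}+\epsilon'E .
\]
Since $E\le C\mathfrak m(\sigma)$, the proposition follows.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\mu_j,q_j,\rho_j$ for the values at $2^j$. Let $\epsilon>0$ be chosen below, and put
\[
E_j=\min\{c_\epsilon q_j\mu_j^2,\ \mu_j/\epsilon\}.
\]
By \eqref{eq:D}, $E_j>0$. For a large $j_0$ define
\[
S_{j_0-1}=0,\qquad S_j=\min\{S_{j-1}+E_j,\ \rho_j^{n-2}\}\quad(j\ge j_0).
\]
Then $S_j>0$ for $j\ge j_0$, and $S_j\le\rho_m^{n-2}+\sum_{m<i\le j}E_i$ for $j_0\le m\le j$.

\textbf{Step 1: $\mu_j\ge c_1S_{j-4}$ for large $j$, with $c_1>0$ independent of $\epsilon$.}
Take $s=2^j$, $a\in[s,2s]$, and a minimizer with its constant $\Lambda$. Let $m$ be the largest index in $[j_0,j-4]$ with $\Lambda>c_0\rho_m^{n-2}$, or $m=j_0-1$ if there is none. Proposition \ref{prop:cost} applies at $\sigma=2^i$ for $m<i\le j-4$. So \eqref{eq:sum} gives $\sum_{m<i\le j-4}E_i\le C\Lambda$. In either case $S_{j-4}\le C\Lambda$.

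Since $\Lambda=C\lambda_++\omega_N$, for large $N$ we get $I'\le-c_1S_{j-4}$ almost everywhere on $[s,2s]$. Recall that $I'\le\omega_N$ on $[0,3s]$ and $I(z_0)\le s^{n-1}$. Integrating and letting $N\to\infty$ gives $D(s)\ge c_1sS_{j-4}$.

By \eqref{eq:D}, $\mu_{j+4}\le C\rho_j^{n-1}2^{-j}=o(\rho_j^{n-2})$. Hence $S_j<\rho_j^{n-2}$ for large $j$, and so
\begin{equation}\label{eq:rec}
S_j=S_{j-1}+E_j\ \ge\ S_{j-4}+\min\{c_\epsilon c_1^2q_jS_{j-4}^2,\ c_1S_{j-4}/\epsilon\}.
\end{equation}

\textbf{Step 2: The sequence $x_j=q_jS_{j-4}$ is bounded.}
We have $q_{j+1}\ge2^{2-n}q_j$. So \eqref{eq:rec} gives
\[
x_{j+4}\ge2^{4(2-n)}\min\{c_\epsilon c_1^2x_j^2,\ c_1x_j/\epsilon\}.
\]
Choose $\epsilon$ with $2^{4(2-n)}c_1/\epsilon\ge2^9$. If $x_j$ is large for one large $j$, then $x_{j+4k}\ge2^{9k}x_j$ for all $k$. But $x_j\le q_j\mu_j/c_1\le C\,2^{2j}$ by \eqref{eq:D}, which allows only the rate $2^{8k}$.

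\textbf{Step 3: Conclusion.}
By Step 2 and \eqref{eq:rec}, $S_j\ge S_{j-4}(1+c'x_j)$ for large $j$, with some $c'>0$. Therefore, for some $c''>0$,
\[
\frac1{S_{j-4}}-\frac1{S_j}\ge\frac{c'q_j}{1+c'x_j}\ge c''q_j .
\]
Summing gives $\sum_jq_j<\infty$. This contradicts \eqref{eq:div}.
\end{proof}

\section{Proof of Theorem \ref{thm:ex}}

Let $\ell(z)=\int L(tz)\varphi(t)\,dt$, where $\varphi\ge0$ is smooth, supported in $[\frac12,1]$, and has integral $1$. For $z\ge1$ we have $L/2\le\ell\le L\le Cz$ and $|\ell^{(k)}|\le C_k\ell z^{-k}$. Since $\int_1^\infty z^2\ell^{-n-1}dz$ is finite and $\ell$ is nondecreasing, $z^3\ell^{-n-1}$ is bounded.

Let $\theta(z)=e^{-1/(z-1)}$ for $z>1$, and $\theta=0$ otherwise. Define $m$ by
\[
m''=\theta z^2\ell^{-n-1},\qquad m=0\ \text{ for }z\le1 .
\]
Then $m'$ is bounded, and $|m^{(k)}|\le C\theta^{2/3}z^{1-k}$ for $0\le k\le4$.

Let $B(\xi)=e^{-1/(1-|\xi|^2)}$ on the unit ball of $\R^{n-1}$, extended by zero. Put
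\[
b(y,z)=\ell^{1-n}B(y/\ell),\qquad p=m\,b .
\]
Write $\mathcal Df=\Div(\xi f)$, so that $\partial_z(\ell^{1-n}f(y/\ell))=-(\ell'/\ell)\ell^{1-n}(\mathcal Df)(y/\ell)$. Then $m''b-\partial_z^2p$ is a combination of $(\mathcal DB)(y/\ell)$ and $(\mathcal D^2B)(y/\ell)$, with coefficients of size $O(\theta^{2/3}z^{-1}\ell^{1-n})$.

For $k=1,2$, the radial function $w_k$ with $\nabla w_k=\xi\,\mathcal D^{k-1}B$ that vanishes outside the unit ball solves $\Delta w_k=\mathcal D^kB$. All derivatives of $B$ and $w_k$ are $O(B^{2/3})$. So the corresponding combination $w$ of $\ell^2w_1(y/\ell)$ and $\ell^2w_2(y/\ell)$ satisfies
\[
\Delta_yw+\partial_z^2p=m''b .
\]
Put $\pi=p\,dz^2+w\,dy^2$ and $k=\pi-\frac{\tr\pi}{n-1}\,g_{\R^n}$. The tensor $k$ is smooth and supported in $\Omega_L$. Using $\ell\le Cz$, we find
\[
|\partial^jk|\le C\big(\theta B(y/\ell)\big)^{2/3}\,z\,\ell^{1-n-j},\qquad j=0,1,2 .
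\]
In particular $k\to0$ at infinity, because $\ell^{n-1}\ge cz^{3(n-1)/(n+1)}\ge cz^{3/2}$.

Since $k-(\tr k)g_{\R^n}=\pi$, the linearized scalar curvature of $k$ is $\partial_i\partial_j\pi_{ij}=m''b$. The nonlinear terms are controlled by
\[
|\partial k|^2+|k||\partial^2k|\le C\theta B(y/\ell)\,z^2\ell^{-2n}=Cm''b .
\]
Hence for small $\epsilon>0$ the metric $g=g_{\R^n}+\epsilon k$ satisfies $R_g\ge(\epsilon-C\epsilon^2)\,m''b$. This is nonnegative and not identically zero. \qed

\end{document}
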